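\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\APT}{\operatorname{APT}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\crit}{\operatorname{crit}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{disclaimer}[thm]{Disclaimer}

\title{Tight contact structures with prescribed algebraic planar torsion in every almost contact class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every almost contact structure on a closed connected manifold of dimension at least $5$ is homotopic to a contact structure whose algebraic planar torsion is exactly $k$, for any given $k\in\{0,1,2,\dots,\infty\}$. In particular, every such homotopy class contains a tight contact structure. In fact it contains infinitely many which are tight, are not weakly fillable, have no Giroux torsion, and are not the concave end of any exact cobordism whose convex end has Giroux torsion.
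\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about which manifolds carry contact structures that are tight and non-fillable, for a reason other than Giroux torsion.

Massot, Niederkr\"uger and Wendl \cite{MNW} defined Giroux torsion in all dimensions, and used it to give the first tight non-fillable examples above dimension three. Moreno \cite{Mo1} then considered certain tight contact structures on the product of a surface with the unit cotangent bundle of a hyperbolic surface. His main theorem says that they are not the concave end of any exact cobordism whose convex end has Giroux torsion. This gave infinitely many contact $5$-manifolds which are tight, not strongly fillable, and free of Giroux torsion. He suggested that an invariant from rational Symplectic Field Theory should lie behind this result. Such an invariant, the \emph{algebraic planar torsion} $\APT$, was later defined by Moreno and Zhou \cite{MZ}.

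There has since been progress in two directions. First, Zhou \cite[Thm.\ B]{Zh} found, for each $k\geq 1$ and each odd dimension $\geq 5$, infinitely many contact manifolds with $\APT=k$. For $k\geq 2$ these satisfy the conclusion of Moreno's theorem, but the underlying manifold is not prescribed. Second, Bowden, Gironella, Moreno and Zhou \cite{BGMZ} constructed tight non-fillable structures on spheres. By \cite[Thm.\ F]{Zh}, which sharpens their work, an almost contact class in dimension $\geq5$ contains a tight structure with no weak filling, \emph{provided that it contains a tight structure at all}. In dimension $\geq 7$ these spheres have $\APT=1$ \cite[Thm.\ E]{Zh}, a value which does not exclude Giroux torsion.

We show that the manifold, the almost contact class and the value of the invariant can be prescribed simultaneously, with no further hypothesis. To our knowledge, even the existence of one tight structure in every almost contact class is new.

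\subparagraph*{On the invariant.} Fix a non-degenerate contact form on a closed contact manifold $(M,\xi)$, and a compatible almost complex structure. Let $V$ be the $\Z_2$-graded rational vector space with a generator $q_\gamma$ for each good Reeb orbit. Virtual counts of connected, genus zero, index $1$ holomorphic buildings with $s\geq1$ positive and $l\geq 0$ negative ends give maps $p^{s,l}:S^sV\to S^lV$. They assemble into a differential $\widehat p$ on
\[
E^kV=\bigoplus_{s=1}^k S^s(SV),
\]
where the outer product is written $\odot$. To compute $\widehat p(w_1\odot\dots\odot w_t)$, one selects $s$ of the monomials $w_i$ and one generator in each, applies $p^{s,l}$ to these generators, and multiplies the result with what is left of the selected monomials. One then sums over all choices, with signs. By definition,
\[
\APT(M,\xi)=\min\{k\geq 0: 1\in \widehat p\,(E^{k+1}V)\}\in\Z^{\geq0}\cup\{\infty\}.
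\]
We use the following facts. The first three are from \cite{MZ}; see Theorems A and B and Section 1.2 there. For the last one, see \cite{Zh}.
\begin{itemize}
\item[\textbf{(A)}] An exact cobordism with concave end $M_-$ and convex end $M_+$ induces chain maps $E^kV_+\to E^kV_-$ which preserve $1$ and do not increase total action. Hence $\APT$ is a contact invariant, and $\APT(M_-)\leq\APT(M_+)$. The value on a disjoint union is the minimum of the values on the components.
\item[\textbf{(B)}] Overtwisted manifolds have $\APT=0$. Manifolds with Giroux torsion in the sense of \cite{MNW} have $\APT\leq 1$. Strongly fillable manifolds have $\APT=\infty$.
\item[\textbf{(C)}] If a compactified moduli space consists of finitely many regular unbroken curves (possibly none), its virtual count is the usual signed count.
\item[\textbf{(D)}] Keeping track of homology classes of curves gives a version with coefficients in the group ring of $H_2(M;\R)$. If this fully twisted torsion is finite, then $(M,\xi)$ has no weak filling.
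\end{itemize}

\subparagraph*{Statement of results.}

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $2n+1\geq5$, with an almost contact structure $\zeta$. For every $k\in\Z^{\geq0}\cup\{\infty\}$, there is a contact structure $\xi_k$ on $M$, homotopic to $\zeta$, with
\[
\APT(M,\xi_k)=k.
\]
It is tight if $k\geq 1$, and it has no weak filling if $1\leq k<\infty$.
\end{thm}

Together with (A) and (B), this gives the conclusion of Moreno's theorem on every almost contact manifold of dimension at least $5$.

\begin{cor}\label{nocob}
Suppose that $(M,\xi_k)$ is the concave end of an exact symplectic cobordism. If $k\geq 2$, the convex end does not have Giroux torsion. If the convex end is $(M,\xi_l)$, then $l\geq k$.
\end{cor}

\begin{cor}\label{everywhere}
Every homotopy class of almost contact structures on a closed connected manifold of dimension at least $5$ contains infinitely many pairwise non-contactomorphic contact structures which are tight, have no weak filling, and have no Giroux torsion.
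\end{cor}

The bound on the dimension is optimal, since there is a closed oriented $3$-manifold with no positive tight contact structure \cite{EH}.

Theorem \ref{main} comes from two independent results. Recall that a contact manifold is \emph{hypertight} if some contact form has no contractible Reeb orbit.

\begin{thm}\label{infinite}
Every $(M,\zeta)$ as in Theorem \ref{main} carries a contact structure $\xi_\infty$, homotopic to $\zeta$, which is the convex end of an exact cobordism whose concave end is hypertight and has $\APT=\infty$. In particular $\APT(M,\xi_\infty)=\infty$.
\end{thm}

\begin{thm}\label{spheres}
For $n\geq2$ and $k\geq1$ there is a contact homotopy $(2n+1)$-sphere $\Sp_k$ with $\APT(\Sp_k)=k$, and with the following property. For every closed connected contact $(2n+1)$-manifold $N$, both the untwisted and the fully twisted algebraic planar torsion of $\Sp_k\#N$ are at most $k$.
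\end{thm}

For Theorem \ref{infinite}, we start from an open book and replace the disk normal to the binding by a punctured torus. We do the same to the binding, to the binding of the binding, and so on. The result is hypertight, and normally bordant to the original manifold, so that we can return to it by Weinstein surgeries. A single replacement is a spinal open book \cite{LVHMW}, and the associated cobordism is of the type studied by Avdek \cite{Av}. The surgery step is the method of Bowden, Crowley and Stipsicz \cite{BCS1,BCS2}. Its use for carrying tightness along a cobordism comes from \cite{BGMZ}. The new ingredient is the iteration, which gives a hypertight representative of the bordism class.

For Theorem \ref{spheres}, we use a spinal open book over a planar surface, whose monodromies are inverse to that of a Brieskorn singularity. Obtaining torsion from a planar surface of this kind is an idea of Wendl and Latschev--Wendl \cite{We2,LW}, taken up in higher dimensions in \cite{Mo2,Zh}. The role of left-handed twists goes back to \cite{BvK,CDvK}. With our choice of monodromy, surgeries along circles suffice to reach a homotopy sphere. We then classify the relevant holomorphic curves by an energy estimate which is insensitive to these surgeries, and to $N$.

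\begin{disclaimer}
The invariant $\APT$ is constructed in \cite{MZ} with Pardon's virtual fundamental cycles, and we use that theory only through (A)--(D). We claim nothing about SFT in higher genus. The tightness of $\xi_\infty$ needs no virtual technique: the classical argument with holomorphic disks rules out exact cobordisms with hypertight concave end and overtwisted convex end \cite{AH,BEM}.
\end{disclaimer}

\section*{Guide to the document}

Theorem \ref{infinite} is proved in Section \ref{hyper}. In Section \ref{models} we construct the spheres $\Sp_k$ and study holomorphic curves in the symplectization of $\Sp_k\#N$; the main estimate is in Section \ref{inleaves}. Section \ref{torsion} contains the computation of the torsion, and the proofs of Theorems \ref{spheres} and \ref{main}.

\paragraph*{Basic notions} Contact structures are co-oriented. We write $R$ for the Reeb vector field of a contact form $\alpha$, and $a$ for the $\R$-coordinate on the symplectization. Almost complex structures are $\R$-invariant, send $\partial_a$ to $R$, and restrict to $d\alpha$-compatible structures on $\xi$. If $\dim M=2n+1$, a curve $u$ with non-degenerate asymptotics has index
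\begin{equation}\label{index}
\ind(u)=(n-2)\chi(u)+2c_1^\tau(u^*\xi)+\sum\mu^\tau_{CZ}(\gamma^+)-\sum\mu^\tau_{CZ}(\gamma^-).
\end{equation}
All our lower bounds rest on the following observation.

\begin{lemma}\label{criterion}
Let $\alpha$ be any contact form for $(M,\xi)$, and suppose that $\APT(M,\xi)<k<\infty$. Then there are $1\leq s\leq k$, non-degenerate forms $\alpha_i\to\alpha$ in $C^\infty$, and connected genus zero index $1$ buildings for $\alpha_i$, with $s$ positive and no negative ends, whose asymptotics converge to closed Reeb orbits of $\alpha$.
\end{lemma}

\begin{proof}
Take a non-degenerate form $\alpha_+>2\alpha$ and $x\in E^kV_+$ with $\widehat p\,x=1$. Take non-degenerate forms $\alpha_i\to\alpha$ with $\alpha_i<\alpha_+$. By (A), we obtain primitives $x_i\in E^kV_i$ of $1$, with uniformly bounded action. The coefficient of $1$ in $\widehat p\,x_i$ is a combination of numbers $p^{s,0}(q_{\gamma_1}\cdots q_{\gamma_s})$ with $s\leq k$, where $q_{\gamma_1}\odot\dots\odot q_{\gamma_s}$ occurs in $x_i$. One of them is non-zero, so its moduli space is non-empty. Now pass to a subsequence, using Arzel\`a--Ascoli.
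\end{proof}

\section{Hypertight models in every bordism class}\label{hyper}

\subsection{Construction of the cobordism}

A group is \emph{bi-ordered} if it has a total order invariant under left and right multiplication. Its positive elements are then closed under products and conjugation. Free groups admit such orders, and so do products of bi-ordered groups, with the lexicographic order.

\begin{defn}
Let $G$ be a bi-ordered group, and $c:M\to K(G,1)$ a map. A contact form on $M$ is \emph{$c$-positive} if $c$ maps each closed Reeb orbit to a conjugacy class of positive elements.
\end{defn}

A $c$-positive form has no contractible orbit. More generally, no non-empty collection of its orbits bounds a genus zero surface, because a product of positive elements is never trivial. By Lemma \ref{criterion}, a closed manifold with a $c$-positive form has $\APT=\infty$.

\begin{prop}\label{cobordism}
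Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq1$. There is an exact cobordism $W$ with concave end $(M,\xi)$, and convex end $(M',\xi')$, together with:
\begin{enumerate}
\item a retraction $\rho:W\to M$, and an isomorphism of symplectic vector bundles $TW\cong\rho^*(TW|_M)$ which is the identity over $M$;
\item a bi-ordered group $G$, a map $c:W\to K(G,1)$ which is constant on $M$, and a $c$-positive contact form for $\xi'$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $n$. By the existence theorem for supporting open books \cite{Gi,BHH}, $(M,\xi)$ is the contact open book
\[
P_\phi\cup(B\times D)
\]
of a Liouville domain $(P^{2n},\lambda)$ and a symplectomorphism $\phi$ which is the identity near $B=\partial P$. Here $P_\phi$ is the mapping torus and $D$ is the unit disk. For $n=0$ we take $P$ finite, $\phi$ the identity and $B$ empty.

Apply the inductive hypothesis to $B$. We get $W_B$, $B'$, $\rho_B$, $G_B$, $c_B$ and a $c_B$-positive form $\alpha'$ on $B'$. (For $n=0$, $W_B$ is empty and $G_B$ is trivial.) Let $P'=P\cup_BW_B$. After adding collars and rescaling, $\lambda$ extends to a Liouville form on $P'$ with $\lambda|_{B'}=\alpha'$. Extend $\phi$ by the identity. Interpolating between $\lambda$ and $\phi^*\lambda$ gives a fiberwise Liouville form $\lambda^v$ on $P'_\phi\to S^1$, which equals $\lambda$ near $W_B\times S^1$.

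\medskip\noindent\textbf{The cobordism.} Let $\Sigma$ be a torus with an open disk removed, and embed $D$ in its interior. Choose a Liouville form $\beta$ on $\Sigma$ which is standard on $D$, and put $\Sigma^\circ=\Sigma\setminus\operatorname{int}D$. The angular coordinate on $\partial D$ extends to a map $\vartheta:\Sigma^\circ\to S^1$. It has degree one on $\partial\Sigma$, so we may arrange that $\beta=t\,d\vartheta$ near $\partial\Sigma$, for a collar coordinate $t$. Let $E\to\Sigma^\circ$ be the pullback of $P'_\phi$ under $\vartheta$, and set
\[
W=E\cup(W_B\times D),\qquad \Lambda=\lambda^v+C\beta .
\]
For large $C$, the form $d\Lambda$ is symplectic, and $\Lambda$ is a positive contact form on the mapping tori over $\partial D$ and $\partial\Sigma$. Near $W_B\times\Sigma$, the Liouville vector field is the sum of those of the two factors. So it points inward along $P_\phi\cup(B\times D)$, and outward along
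\[
M'=P'_\phi\cup(B'\times\Sigma).
\]
After rounding corners, $W$ is an exact cobordism. Its concave end is, by definition, the contact open book of $(P,\phi)$.

\medskip\noindent\textbf{The retraction.} Extend $\rho_B$ by the identity to $\rho_P:P'\to P$. This map commutes with $\phi$. Let $\rho_\Sigma:\Sigma\to D$ be the identity on $D$, and $\vartheta:\Sigma^\circ\to\partial D$ elsewhere. Applying $\rho_P$ in the fibers and $\rho_\Sigma$ in the base defines a retraction $\rho:W\to M$.

The bundle $TW$ is the sum of the vertical bundle of $W\to\Sigma$ and its symplectic complement. On the first summand, we use the isomorphism given for $W_B$, extended by the identity over $P$. The second is isomorphic to the pullback of $T\Sigma$, hence trivial, and any trivialization gives the isomorphism we need.

\medskip\noindent\textbf{The Reeb orbits.} Order the free group $\pi_1(\Sigma/D)$ so that the class of $\partial\Sigma$ is positive; this holds for any bi-order or for its reverse. Give $G=\pi_1(\Sigma/D)\times G_B$ the lexicographic order. Extend $c_B$ by a constant over $P$. It is then $\phi$-invariant, and together with the projection to $\Sigma$ it defines
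\[
c:W\to(\Sigma/D)\times K(G_B,1),
\]
which is constant on $M$.

On $B'\times\Sigma$, the Reeb vector field of $\Lambda|_{M'}$ is that of $\alpha'$, which we call $R'$. On $P'_\phi$ it is positively transverse to the fibers. On the rounded corner $B'\times[0,1]\times S^1$ the form is $f\alpha'+g\,d\vartheta$, for functions on $[0,1]$ with $f'\leq0\leq g'$, and the Reeb vector field is a positive multiple of $g'R'-f'\partial_\vartheta$. Thus a closed orbit either projects to a positive multiple of $\partial\Sigma$, or is a closed orbit of $R'$ in some $B'\times\{pt\}$. In both cases its class in $G$ is positive.
\end{proof}

\subsection{Proof of Theorem \ref{infinite}}

We follow the method of \cite{BCS2}. By \cite{BEM}, $\zeta$ is homotopic to a contact structure $\xi$. Take $W$, $\rho$ and $(M',\xi')$ from Proposition \ref{cobordism}, so that $M'$ is hypertight and $\APT(M',\xi')=\infty$.

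Consider manifolds equipped with a map to $M$, and with a stable isomorphism between their tangent bundle and the pullback of $\xi$. Such data determine a stable complex structure. By part 1 of the proposition, $W$ is a bordism of such manifolds from $(M,\mathrm{id})$ to $(M',\rho)$, and the stable complex structures on the ends are those of $\xi$ and $\xi'$. Since bordism is a symmetric relation, there is also a bordism $Z^{2n+2}$ from $(M',\rho)$ to $(M,\mathrm{id})$.

By surgery below the middle dimension in the interior of $Z$ \cite[Thm.\ 1.2]{Wa2}, we may assume that $Z\to M$ is an isomorphism on $\pi_i$ for $i\leq n$. This map is the identity on the end $M$, so the pair $(Z,M)$ is $n$-connected. Wall \cite{Wa1} proved that a cobordism which is $n$-connected relative to one end, where $n\leq\dim Z-4$, is built from that end with handles of index $>n$. This applies since $n\geq2$. Dually, $Z$ is built from $M'$ with handles of index at most $n+1$.

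The pair $(SO/U,\,SO(2n+2)/U(n+1))$ is $(2n+1)$-connected. Hence the stable complex structure of $Z$ comes from an almost complex structure which extends the one given by $\xi'$ along $M'$. We now apply Eliashberg's theorem \cite[Thm.\ 13.1]{CE}: an almost complex cobordism of dimension $2n+2\geq6$, with handles of index at most $n+1$, has a Weinstein structure in its homotopy class which induces the given contact structure on the concave end. We get a contact structure $\xi''$ on the convex end $M$, which is stably homotopic to $\zeta$.

By the same connectivity, $\zeta$ is the connected sum of $\xi''$ with a stably trivial almost contact structure on $S^{2n+1}$ \cite[\S2.3]{BCS2}. Every such class on the sphere has a Stein fillable representative; this is a special case of \cite[Thm.\ 1.2]{BCS2}. The boundary connected sum of $Z$ with the corresponding filling is the required cobordism, and (A) gives $\APT(M,\xi_\infty)=\infty$. \qed

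\section{Model contact spheres}\label{models}

Fix $n\geq2$ and $k\geq1$.

\subsection{Construction of the model contact manifolds}\label{construction}

\paragraph*{The paper.} Choose pairwise coprime integers $m_0,\dots,m_n$ with
\[
m:=\min m_i>\max\{2k+2,\,2n+2\},
\]
and let $B$ be the link of the singularity $\sum z_i^{m_i}=0$ in the unit sphere of $\mathbb{C}^{n+1}$. The form $\lambda=\frac1{2\pi}\sum m_i(x_idy_i-y_idx_i)$ restricts to a contact form $\alpha_B$ on $B$. We denote its kernel by $\xi_B$ and its Reeb vector field by $R_B$. The Reeb flow is
\[
\varphi^t(z)=(e^{2\pi \mathrm{i}t/m_0}z_0,\dots,e^{2\pi \mathrm{i}t/m_n}z_n),
\]
so all periods are at least $m$.

The Milnor fiber is a Liouville domain for $\lambda$, on which the monodromy $\varphi=\varphi^1$ acts with finite order, preserving $\lambda$. Let $P$ be its completion. By equivariant Gray stability, the complement of the skeleton of $P$ is $((0,\infty)\times B,f\alpha_B)$, where $f$ is the first coordinate and $\varphi$ acts on the second factor as $\varphi^1$. We put $f=0$ on the skeleton. Since the Milnor fiber does not contain the origin, every periodic point of $\varphi$ has period at least $m$.

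Consider the mapping torus
\[
\mathcal T=(P\times\R)/\,(y,\vartheta+1)\sim(\varphi^{-1}(y),\vartheta),
\]
with the contact form $\lambda+\epsilon\,d\vartheta$. Here $\epsilon>0$ is a small parameter, to be chosen last. On $\{f>0\}$ we use the coordinate $b=\varphi^{-\vartheta}(y)\in B$. This identifies that region with $(0,\infty)\times B\times\R/\Z$, and the form with
\begin{equation}\label{paperform}
f\alpha_B+(\epsilon+f)\,d\vartheta.
\end{equation}
By \cite{Br,Mi}, $B$ is an integral homology $(2n-1)$-sphere, $P$ is simply connected, and $\mathcal T$ is homotopy equivalent to $S^{2n+1}\setminus B$. So $\mathcal T$ has the homology and the fundamental group of a circle.

\paragraph*{The surface.} We need an open Riemann surface $(F,J_F)$ of genus zero with $k+1$ ends, and a function $r:F\to(0,3)$, such that:
\begin{itemize}
\item $\beta=dr\circ J_F$ satisfies $d\beta>0$, and $\Sigma=\{r\geq1\}$ is compact and connected;
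\item $\{r\leq1\}$ is the union of cylinders $F_j=(0,1]\times\R/\epsilon\Z$, for $j=0,\dots,k$, with coordinates $(r,\theta)$ in which $J_F\partial_r=-r\partial_\theta$, so that $\beta=d\theta/r$.
\end{itemize}
To obtain it, take a compact planar Stein surface with potential $\psi\leq0$, where $\psi=e^s-1$ in holomorphic collar coordinates $s+\mathrm{i}\vartheta$, with $s\leq0$ and $\vartheta\in\R/\Z$ (cf.\ \cite[Lemma 4.1]{LW}). On it, set $r=2-\epsilon\psi/4$. Prolong the collars, and write $x=\epsilon s$ and $\theta=\epsilon\vartheta$. Extend $r$ as a strictly concave function of $x$ which equals $\sqrt{5-2x}$ on $[2,5/2)$. This is possible, since the slopes at $x=0$ and $x=2$ are $-1/4$ and $-1$, and the average slope between them is $-1/2$.

We call $B\times\Sigma$ the \emph{spine}, and $B\times F_j$ the $j$-th \emph{leg}.

\paragraph*{The contact form.} Fix a convex function $\overline K:[0,3]\to\R$ such that $\overline K(r)=r$ for $r\geq1$, $\frac12<\overline K<1$ on $[0,1)$, and $\overline K$ has a non-degenerate minimum at some $r_*\in(\frac34,1)$. For small $\epsilon$, modify it on $[0,\frac14)$, keeping it convex, so that $\overline K(r)=1-r/\epsilon$ near $0$. On $B\times F$ we have the contact form
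\[
\overline\alpha=\frac r{\overline K}\,(\alpha_B+\beta),
\]
which on the legs equals $(r\alpha_B+d\theta)/\overline K$. For small $r$, it coincides with (\ref{paperform}) under $f=r/\overline K$. We may therefore close up the $j$-th leg with a copy $\mathcal T_j$ of a small sublevel set of $f$ in $\mathcal T$. We obtain a closed contact manifold
\[
M_k=(B\times F)\cup\mathcal T_0\cup\dots\cup\mathcal T_k .
\]

We will also need a perturbation of $\overline\alpha$. On $(0,3]\times B$, let $\omega=d(r\alpha_B)$. Define $J_0$ by $J_0\partial_r=R_B$ and a fixed compatible complex structure $J_B$ on $\xi_B$. Gradients and norms will refer to the metric $\omega(\cdot,J_0\cdot)$. Choose a function $h$ on $B\cong\{r_*\}\times B$ which is Morse--Smale and has a unique local minimum $b_0$. Put
\[
h_0=-h,\qquad h_1=\dots=h_k=h,\qquad K_j(r,b)=\overline K(r)+\delta\chi(r)h_j(b),
\]
where $\chi\geq0$ is supported in $(\frac34,1)$ and equals $1$ near $r_*$. Fix $\delta>0$ so small that $K_j>\frac12$, and that $\partial_rK_j$ has the sign of $r-r_*$. The critical points of $K_j$ are the points $(r_*,x)$ with $x\in\crit(h)$, and their Morse index is $\ind_x(h_j)$.

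Let $K$ be the function which is $r$ on the spine and $K_j$ on the $j$-th leg. Define
\[
\alpha=\frac rK\,(\alpha_B+\beta)\quad\text{on }B\times F,
\]
and $\alpha=\overline\alpha$ elsewhere. Both forms have the same kernel $\xi$. We write
\[
Q=[\tfrac14,3]\times B,\qquad U=\{r\geq\tfrac14\}\subset B\times F,\qquad v=(r,b):U\to Q.
\]
It will be important that \emph{the data $\omega$, $J_0$, $K_j$ on $Q$ do not depend on $\epsilon$}.

\subsection{Reeb orbits and index computations}

On the spine, $R=R_B$. On a leg, $R$ is the sum of $K\partial_\theta$ and the lift of $J_0\nabla K$ to $\xi$. In both cases
\begin{equation}\label{reebv}
dv(R)=J_0\nabla K.
\end{equation}
On the part of a leg where $K=\overline K$, we have
\begin{equation}\label{reebleg}
R=(\overline K-r\overline K')\,\partial_\theta+\overline K'R_B.
\end{equation}
For $x\in\crit(h)$, the $\theta$-circle over $(r_*,x)$ in the $j$-th leg is a simple Reeb orbit $\gamma_{j,x}$, of action $\epsilon/K<2\epsilon$. We call these orbits and their covers \emph{critical}, and abbreviate $\gamma_j=\gamma_{j,b_0}$. An orbit is \emph{short} if its action is at most
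\[
L=2(k+1)\epsilon .
\]

\begin{lemma}\label{orbits}
For small $\epsilon$, every short orbit of $\alpha$ is critical and non-degenerate. In the $\theta$-invariant trivialization, $\mu_{CZ}(\gamma_{j,x})=n-\ind_x(h_j)$.
\end{lemma}

\begin{proof}
Orbits in the spine have action at least $m>L$. In a leg, the region $\{r\geq\frac14\}$ is invariant, and orbits there project to orbits of $J_0\nabla K_j$. The periods of non-constant closed orbits of this fixed vector field are bounded away from zero \cite{Yo}. So for small $\epsilon$, short orbits project to critical points. Along them the linearized flow is $\exp(tJ_0\nabla^2K_j)$, where $t\leq L$ is small. This gives non-degeneracy and the index.

For $0<r<\frac14$ we have $-1/\epsilon\leq\overline K'<0$. By (\ref{reebleg}), a short orbit there would give a closed orbit of $R_B$ of period at most $2k+2<m$. Finally, closed orbits in $\mathcal T_j$ have action at least $m\epsilon>L$.
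\end{proof}

\subsection{Surgery}\label{surgery}

The manifold $\mathcal T_j\cup(B\times F_j)$ is a homology circle, whose first homology is generated by any $\gamma_{j,x}$. So $\det_{\mathbb C}\xi$ is trivial on it, and by changing the trivialization we can shift all the indices $\mu_{CZ}(\gamma_{j,x})$ by the same arbitrary even integer. For $j\geq1$, choose a trivialization $\tau_j$ such that
\begin{equation}\label{negative}
|\gamma_{j,x}|\leq0\quad\text{for all }x\in\crit(h),\qquad\text{where }|\gamma|:=\mu^{\tau_j}_{CZ}(\gamma)+n-2 .
\end{equation}
Choose an isotropic circle in $\mathcal T_j$ which generates $\pi_1(\mathcal T_j)$. The framings of its symplectic normal bundle form a torsor over $\pi_1(U(n-1))=\Z$, and there is one for which $\tau_j$ extends over the Weinstein $2$-handle. We define $\Sp_k$ to be the result of contact surgery on $M_k$ along these $k$ framed circles. No surgery is done in $\mathcal T_0$.

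\begin{lemma}\label{topology}
We have $H^2(M_k;\Z)=0$, and $\Sp_k$ is a homotopy sphere.
\end{lemma}

\begin{proof}
The group $\pi_1(B)$ maps trivially to $\pi_1(\mathcal T_j)$. By van Kampen's theorem, $\pi_1(M_k)=\pi_1(F)$, which is free on the $k$ surgery circles. The inclusion $B\times S^1\to\mathcal T_j$ is an isomorphism on $H_1$, and $B\times F$, $B\times S^1$ and $\mathcal T_j$ have no homology in degrees $2,\dots,n$. By Mayer--Vietoris, $H_i(M_k)=0$ for $2\leq i\leq n$. This gives the first claim, and shows that the trace of the surgeries is $n$-connected. The trace is obtained from $\Sp_k$ by attaching handles of index $2n\geq n+2$. So $\Sp_k$ is $n$-connected, and we conclude by Poincar\'e duality.
\end{proof}

Now let $N$ be a closed connected contact manifold, with a contact form scaled to have no short orbits. We form
\[
Y=\Sp_k\#N,
\]
taking the connected sum inside $\mathcal T_0$. Thus $Y$ arises from $M_k\sqcup N$ by attaching subcritical handles, of index $1$ and $2$.

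We recall the effect of such a handle on Reeb dynamics \cite{Yau,Laz}. Fix an action bound, up to which all orbits are non-degenerate, and a neighbourhood of an attaching sphere in general position. If the handle is thin enough, the new manifold has a contact form which is unchanged outside of that neighbourhood. Up to the action bound, its orbits are the old ones, together with finitely many non-degenerate orbits in the belt sphere. The latter satisfy $\mu_{CZ}+n-2>0$, with respect to spanning disks in the belt sphere.

We therefore get a contact form on $Y$, still called $\alpha$, which is unchanged on $U$. Its short orbits are the critical ones, and \emph{handle orbits}, which lie outside $U$. Let $Y_j$ be the component of $Y\setminus\{r>1\}$ containing the $j$-th leg. Then:
\begin{itemize}
\item[\textbf{(E)}] In $Y_0$, the handle orbits are contractible, whereas $\gamma_0$ is non-zero in $H_1(Y_0)$.
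\item[\textbf{(F)}] For $j\geq1$, the trivialization $\tau_j$ extends over $Y_j$, and the handle orbits in $Y_j$ have $|\gamma|>0$.
\end{itemize}
All further smallness conditions on $\epsilon$ will depend only on $k$ and the data on $Q$, and not on $N$.

\subsection{Foliation by holomorphic curves}

Over $U$ we have $\xi=\xi_B\oplus H$, where $H=\{X-\beta(X)R_B:X\in TF\}\cong TF$. Set $J=J_B\oplus J_F$ there, and extend it in any way to an $\alpha$-compatible almost complex structure on $\R\times Y$. On $\R\times U$, define a $1$-form with values in $v^*TQ$ by
\[
\Theta=dv+\nabla K\otimes da .
\]
Here $\nabla K$ means $\partial_r$ on the spine, and $\nabla K_j$ on the $j$-th leg.

\begin{lemma}\label{theta}
The form $\Theta$ is surjective, and $\Theta\circ J=J_0\circ\Theta$.
\end{lemma}

\begin{proof}
On the legs $v$ is a submersion, and on the spine $\Theta=d(r+a)\,\partial_r+db$. Complex linearity is clear on $\xi_B$, and it is (\ref{reebv}) on $\langle\partial_a,R\rangle$. The element of $H$ over $X\in TF$ is sent to $dr(X)\partial_r-dr(J_FX)R_B$, which is complex linear in $X$.
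\end{proof}

So $\ker\Theta$ is a field of complex lines. It is integrable: over the spine its leaves are the graphs $\{a+r=\mathrm{const},\ b=\mathrm{const}\}$, and over a leg it is spanned by $\partial_\theta$ and $\partial_a-\nabla K_j$. The leaves come in three types:
\begin{enumerate}
\item (\textbf{planar} leaves) A graph over $\{b\}\times\Sigma$, continued in each leg by the cylinder over the flow line of $-\nabla K_j$ which starts at $(1,b)$. It has genus zero, one simple positive end in each leg, and no negative ends.
\item (\textbf{flow-line} cylinders) The cylinder over a flow line of $-\nabla K_j$ in $\{r=r_*\}$, that is, over a negative gradient line of $h_j$ from some $x_-$ to some $x_+$. Its positive end is $\gamma_{j,x_+}$ and its negative end is $\gamma_{j,x_-}$. Constant flow lines give trivial cylinders.
\item (\textbf{exiting} leaves) The cylinder over a flow line in $\{r<r_*\}$. It reaches $\{r=\frac14\}$.
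\end{enumerate}
Let $u_0$ be the planar leaf with $b=b_0$, which is unique up to translation. Its ends are $\gamma_0,\dots,\gamma_k$. The function $h_0(b)$ does not increase along flow lines of $-\nabla K_0$, and $b_0$ is its unique maximum. Hence $u_0$ is the only planar leaf with an end at $\gamma_0$.

\subsection{Holomorphic curves lie in leaves}\label{inleaves}

Call a holomorphic curve $u$ in $\R\times Y$ \emph{short} if it is connected and non-constant, and its positive ends have total action at most $L$. All its asymptotics are then short. Let $\nu_j^\pm(u)$ be the total multiplicity of its positive and negative ends at critical orbits of the $j$-th leg.

Let $\pi:\R\times U\to F$ be the projection. The map $\pi\circ u$ is proper away from the circles $\{r=r_*\}$. Denote by $\deg(u)$ its degree over $\{r>r_*\}$. Its degree over the annulus $F_j\cap\{\frac14<r<r_*\}$ is then
\begin{equation}\label{degj}
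\deg(u)-\nu_j^+(u)+\nu^-_j(u).
\end{equation}
Over the interior of $\Sigma$ the map $\pi$ is holomorphic, and its fibers contain no short orbits, so that $u$ cannot lie in one of them. Therefore $\deg(u)\geq0$, with equality if and only if $u$ avoids $\{r>1\}$. Set
\[
w(u)=\sum_{j=0}^k\big(\nu_j^+(u)-\nu_j^-(u)-\deg(u)\big).
\]

\begin{prop}\label{key}
For small $\epsilon$, every short curve satisfies $w(u)\geq0$. If $w(u)=0$, then either $u$ avoids $\{r>\frac13\}$, or it is a branched cover of a planar leaf or of a flow-line cylinder.
\end{prop}

The idea is that the level sets of $a$ on $u$ are so short that an isoperimetric inequality applies. It is similar in spirit to the proof that Floer trajectories of a small autonomous Hamiltonian are gradient lines \cite{SZ}.

\begin{proof}
All constants below are independent of $\epsilon$ and $N$.

\medskip\noindent\textbf{Step 1: a non-negative $2$-form.} By Lemma \ref{theta}, the form
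\[
\Theta^*\omega:=\omega(\Theta\cdot,\Theta\cdot)=d(r\alpha_B)+da\wedge v^*(\iota_{\nabla K}\omega)
\]
takes the value $|\Theta X|^2$ on $(X,JX)$. We cut it off in the region $\frac14\leq r\leq\frac34$. There $K=\overline K$, and $\alpha=f\alpha_B+g\,d\theta$, where $f=r/\overline K$ and $g=1/\overline K$ have positive derivatives. Consider
\[
\Omega_1=d\alpha_B,\qquad\Omega_2=(dr+\overline K'da)\wedge\alpha_B,\qquad\Omega_3=dr\wedge(f'\alpha_B+g'd\theta).
\]
We have $\Theta^*\omega=r\Omega_1+\Omega_2$ and $d\alpha=f\Omega_1+\Omega_3$. In the complex splitting $\langle\partial_a,R\rangle\oplus\xi_B\oplus H$, the form $\Omega_1$ sees only the $\xi_B$-component, on which it is positive, and $\Omega_3$ sees only the $H$-component. Since $d\alpha|_\xi=v^*\omega/\overline K$ and $dr(R)=0$, we find
\[
\Omega_2(X,JX)=(dr+\overline K'da)(X)^2+\alpha_B(X)^2,\qquad\Omega_3(X,JX)\geq dr(X)^2 .
\]
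Choose a smooth function $\sigma(r)\in[0,1]$ which vanishes for $r\leq\frac12$ and equals $1$ for $r\geq\frac23$. Choose $\kappa(r)\geq0$ supported in $(\frac14,\frac34)$ and positive on $[\frac13,\frac23]$. Put
\[
\Phi(r)=\int_{1/4}^r(\sigma^2+\kappa f'),
\]
and scale $\kappa$ so that $\Phi(r)=r$ for $r\geq\frac34$. We obtain a smooth $2$-form on $\R\times Y$ by setting
\[
\Omega=\begin{cases}\Theta^*\omega,& r\geq\frac34,\\ \Phi\,\Omega_1+\sigma^2\,\Omega_2+\kappa\,\Omega_3,&\frac14\leq r\leq\frac34,\\0,&\text{outside }U.\end{cases}
\]
It is non-negative on complex lines. Extending $\sigma$ and $\Phi$ by zero outside $U$, we can write
\begin{equation}\label{Omega}
\Omega=d(\Phi\alpha_B)+\kappa g'\,dr\wedge d\theta+da\wedge\mu,\qquad\mu=\sigma^2v^*(\iota_{\nabla K}\omega).
\end{equation}
Note that $\Phi>0$ on the support of $\sigma$, and $\kappa>0$ on the support of $d\sigma$. Hence
\begin{equation}\label{control}
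e(X)^2\leq C\,\Omega(X,JX)\quad\text{if }da(X)=0,\qquad\text{where }e(X):=\sigma|dv(X)|+|d\sigma(X)| .
\end{equation}

\medskip\noindent\textbf{Step 2: an isoperimetric inequality.} We claim that every loop $\gamma$ in $Y$ satisfies
\begin{equation}\label{iso}
\Big|\oint_\gamma\mu\Big|\leq C\ell^2,\qquad\text{where }\ell=\oint e(\dot\gamma).
\end{equation}
Split $K_j$ as $\overline K+\delta\chi h_j$. This writes $\mu$ as a sum of $k+2$ terms $\varsigma^2v^*\mu'$, where $\mu'$ is a fixed $1$-form on $Q$, and $\varsigma\geq0$ is a function supported in $U$ with $\varsigma|dv|+|d\varsigma|\leq Ce$. For the term coming from $\overline K$ we take $\varsigma=\sigma$. For the others, we take a function of $r$ on the $j$-th leg which is supported in $(\frac34,1)$ and equals $1$ on the support of $\chi$.

Let $\varsigma_0$ be the minimum of $\varsigma$ along $\gamma$. There we have $\varsigma^2-\varsigma_0^2\leq2\varsigma\oint|d\varsigma(\dot\gamma)|$, so
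\[
\Big|\oint_\gamma(\varsigma^2-\varsigma_0^2)\,v^*\mu'\Big|\leq C\ell^2.
\]
If $\varsigma_0=0$, we are done. Otherwise $v\circ\gamma$ is a loop in $Q$, of length at most $C\ell/\varsigma_0$. The integral of $\mu'$ over a loop in $Q$ is bounded by a constant times its length squared. This is obvious for long loops, and for short ones we subtract from $\mu'$ a form with constant coefficients in a chart. So $\varsigma_0^2|\oint v^*\mu'|\leq C\ell^2$, which proves (\ref{iso}).

\medskip\noindent\textbf{Step 3: the estimate.} Let $\mathcal E=\int u^*\Omega\geq0$. All integrals converge, since $u$ approaches its asymptotics exponentially and $dv$ vanishes along the critical orbits. We integrate the three terms of (\ref{Omega}).

The first contributes zero by Stokes' theorem, because $\Phi\alpha_B$ vanishes along all short orbits. The form $dr\wedge d\theta$ is negative on $F$, so by (\ref{degj}) the second contributes $c_0\epsilon\,w(u)$, where $c_0=\int\kappa g'\,dr>0$.

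For the third, let $\Gamma_c$ be a regular level set of the proper function $a\circ u$, oriented as the boundary of $\{a\circ u\leq c\}$. By the Cauchy--Riemann equation, $u^*\alpha$ is positive on $\Gamma_c$, and by Stokes' theorem its integral is at most $L$. Parametrize $\Gamma_c$ so that $u^*\alpha=dt$, and put $X=\partial_tu$. Then $da(X)=0$ and $da(-JX)=1$, so the coarea formula gives
\begin{equation}\label{coarea}
\int_\R\oint_{\Gamma_c}\Omega(X,JX)\,dt\,dc\leq\mathcal E .
\end{equation}
Apply (\ref{iso}) to each component of $\Gamma_c$, and then Cauchy--Schwarz, (\ref{control}) and (\ref{coarea}). We get
\[
\Big|\int u^*(da\wedge\mu)\Big|\leq\int_\R\Big|\oint_{\Gamma_c}u^*\mu\Big|\,dc\leq CL\int_\R\oint_{\Gamma_c}e(X)^2\,dt\,dc\leq C'L\,\mathcal E .
\]
Take $\epsilon$ so small that $C'L\leq\frac12$. Then $0\leq\mathcal E\leq2c_0\epsilon\,w(u)$.

\medskip\noindent\textbf{Step 4: the case of equality.} If $w(u)=0$, then $u^*\Omega$ vanishes identically. By the bound on $\Omega_3$, the function $r\circ u$ is locally constant wherever it takes values in $(\frac13,\frac23)$. Since $u$ is connected and there are no short orbits in this region, $u$ does not meet it. So either $u$ avoids $\{r>\frac13\}$, or it lies in $\{r\geq\frac23\}$. In the latter case $u^*\Theta=0$, and $u$ is a proper non-constant holomorphic map to a leaf. It is therefore a branched cover of the whole leaf, which cannot be an exiting one.
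\end{proof}

\subsection{Regularity}

\begin{lemma}\label{regular}
For small $\epsilon$, the curve $u_0$ has index $1$ and is Fredholm regular. A non-trivial flow-line cylinder has index $\ind_{x_-}(h_j)-\ind_{x_+}(h_j)\geq1$, and is Fredholm regular.
\end{lemma}

\begin{proof}
Let $u$ be one of these curves. It is embedded, so its index is that of the normal Cauchy--Riemann operator $\mathbf D^N_u$, and it is regular if $\mathbf D^N_u$ is surjective \cite{We1}. We identify its normal bundle with $u^*v^*TQ$ by means of $\Theta$. By Lemma \ref{theta}, $\Theta\circ\bar\partial_Ju'=(u'^*\Theta)^{0,1}$ for any map $u'$. Linearizing at $u$, where $u^*\Theta=0$, we obtain
\[
\mathbf D^N_u\eta=(\mathcal D\eta)^{0,1},\qquad\mathcal D\eta:=\nabla\eta+(\nabla_\eta\nabla K)\otimes da,
\]
with $\nabla$ the Levi-Civita connection of $Q$.

Along $u$, the map $v$ follows flow lines of the $-\nabla K_j$, parametrized by $a$. For $u_0$ there is one for each leg, and they agree over the spine. Trivialize $TQ$ along them by a fixed Hermitian connection. Then $\omega$ becomes the standard form $\omega_0$, and
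\[
\mathcal D\eta=d\eta+A\eta\otimes da,
\]
where the matrix $A$ is bounded independently of $\epsilon$, and is constant on each component of each $\Gamma_c$.

Let $\eta\in\ker\mathbf D_u^N$, so that $\eta$ decays exponentially and $\mathcal D\eta$ is complex linear. The $2$-form
\[
\omega_0(\mathcal D\eta\,\cdot,\mathcal D\eta\,\cdot)=\eta^*\omega_0+da\wedge\omega_0(A\eta,d\eta)
\]
is non-negative. As in (\ref{coarea}), its integral $\mathcal E$ is at least $\int_\R\oint_{\Gamma_c}|\partial_t\eta|^2dt\,dc$. The term $\eta^*\omega_0$ integrates to zero. On a component of $\Gamma_c$, subtracting a constant from $\eta$ does not change $\oint\omega_0(A\eta,d\eta)$, so
\[
\Big|\oint\omega_0(A\eta,d\eta)\Big|\leq\|A\|\Big(\oint|\partial_t\eta|\,dt\Big)^2\leq\|A\|\,L\oint|\partial_t\eta|^2dt .
\]
Hence $\mathcal E\leq CL\,\mathcal E$, and for small $\epsilon$ we conclude that $\mathcal D\eta=0$.

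Thus $\eta$ is determined by its value at one point, and on each leg it is a decaying solution of the linearized gradient flow. For $u_0$, it is tangent to the stable manifold of $(r_*,b_0)$ for $-\nabla K_0$, which has dimension one. So $\dim\ker\mathbf D^N_{u_0}\leq1$. For a cylinder, the Morse--Smale condition gives $\dim\ker\mathbf D_u^N\leq\ind_{x_-}(h_j)-\ind_{x_+}(h_j)$.

Our trivialization is $\theta$-invariant at the ends. By Riemann--Roch and Lemma \ref{orbits},
\[
\ind\mathbf D^N_{u_0}=n(1-k)+kn+\big(n-(2n-1)\big)=1,
\]
and a cylinder has index $\ind_{x_-}(h_j)-\ind_{x_+}(h_j)$. In both cases the cokernel vanishes.
\end{proof}

We now fix $\epsilon$ so that the results of this section hold.

\section{Non-fillable structures with no Giroux torsion}\label{torsion}

\subsection{The lower bound}

The homological part of the next argument is as in \cite{LW}.

\begin{prop}\label{lower}
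We have $\APT(\Sp_k)\geq\APT(M_k)\geq k$.
\end{prop}

\begin{proof}
The first inequality follows from (A). For the second we use the unperturbed form $\overline\alpha$. We have
\[
H_1(M_k)=H_1(F)=\Z^{k+1}/(1,\dots,1),
\]
where the $j$-th basis vector $e_j$ is the $\theta$-circle of the $j$-th leg. By convexity, $\overline K-r\overline K'$ is non-negative, and it vanishes only on the interval where $\overline K(r)=r$. By (\ref{reebleg}), and since the flow in $\mathcal T_j$ increases $\vartheta$, there are two kinds of closed orbits. Those of the first kind represent a positive multiple of some $e_j$. Those of the second kind lie in the region where $\overline\alpha=\alpha_B+\beta$, and are closed orbits of $R_B$ in some $B\times\{pt\}$.

Suppose that $\APT(M_k)<k$, and apply Lemma \ref{criterion}. The $s\leq k$ limit orbits add up to zero in homology. They involve at most $k$ of the $e_j$, so all of them are of the second kind.

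Fix a trivialization of $\det_{\mathbb C}\xi$ on $M_k$, which exists by Lemma \ref{topology}. Its restriction to $B\times\{pt\}$ is unique up to homotopy, since $H^1(B;\Z)=0$. We may therefore compute indices with the holomorphic volume form $dz_0\wedge\dots\wedge dz_n/d(\sum z_i^{m_i})$ on the cone over $B$. The flow $\varphi^t$ is unitary, and multiplies this form by $\exp(2\pi\mathrm{i}t(\sum1/m_i-1))$. The linearized flow is trivial along $F$. So an orbit of the second kind, of period $T\geq m$, has mean index
\[
2T\Big(\sum\frac1{m_i}-1\Big)<-m .
\]
The mean index is continuous, and differs from the Conley--Zehnder index by at most $n$ \cite{SZ}. By (\ref{index}), the buildings of Lemma \ref{criterion} eventually have index at most
\[
(n-2)(2-s)+s(n-m)=2n-4+s(2-m)<0 .
\]
This is a contradiction, since they have index $1$.
\end{proof}

\subsection{Investigating $k$-torsion}

\paragraph*{Setup.} Let $\mathbf u$ be a stable, connected, genus zero, index $1$ building in $(\R\times Y,J)$, possibly nodal, with arbitrary negative ends. We assume that its positive ends are either
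\begin{itemize}
\item the orbits $\gamma_j$ for $j$ in a non-empty set $I\subseteq\{0,\dots,k\}$, or
\item a single orbit $\gamma_{j,x}$ with $j\geq1$, in which case we put $I=\{j\}$.
\end{itemize}
Their total action is less than $L$, so every non-constant component of $\mathbf u$ is short. Let $\deg(\mathbf u)$ and $w(\mathbf u)$ be the sums of $\deg$ and $w$ over these components. Let $\nu$ be the total multiplicity of the negative ends of $\mathbf u$ at critical orbits. By Proposition \ref{key},
\begin{equation}\label{wtotal}
w(\mathbf u)=|I|-\nu-(k+1)\deg(\mathbf u)\geq0 .
\end{equation}
If equality holds, then every component has $w=0$. As $\mathbf u$ is connected and has an end in $\{r\geq\frac23\}$, all its non-constant components then cover planar leaves or flow-line cylinders. Going down from the top level, we see that the positive ends of each level have total multiplicity at most one in each leg. So all the covers have degree one, and distinct components of a level lie in different legs. In genus zero, this excludes nodes and constant components.

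\paragraph*{Classification.} By (\ref{wtotal}), there are three cases.

\medskip\noindent\textbf{Case 1: $\deg(\mathbf u)\geq1$.} Then $\deg(\mathbf u)=1$, $I=\{0,\dots,k\}$, $\nu=0$ and $w(\mathbf u)=0$. So $\mathbf u$ is a planar leaf, with a chain of flow-line cylinders on top of each end. No non-constant flow line ends at the maximum $b_0$ of $h_0$. Hence the planar leaf has an end at $\gamma_0$, and it is $u_0$. No non-constant flow line starts at the minimum $b_0$ of $h_j$, for $j\geq1$. Therefore $\mathbf u=u_0$.

\medskip In the other two cases $\deg(\mathbf u)=0$. Then $\mathbf u$ lies over a single $Y_j$, so that $I=\{j\}$ and $\nu\leq1$.

\medskip\noindent\textbf{Case 2: $\deg(\mathbf u)=0$ and $\nu=1$.} Then $w(\mathbf u)=0$, and $\mathbf u$ is a chain of flow-line cylinders. Since it has index $1$, it is a single one, by Lemma \ref{regular}. As in Case 1, its positive end is not $\gamma_0$.

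\medskip\noindent\textbf{Case 3: $\deg(\mathbf u)=0$ and $\nu=0$.} All negative ends, if any, are handle orbits. For $j=0$ this contradicts (E). For $j\geq1$, we get from (\ref{index}), (\ref{negative}) and (F) that
\[
\ind(\mathbf u)=|\gamma_{j,x}|-\sum|\gamma^-|\leq0 .
\]
So this case does not occur.

\begin{proof}[Proof of Theorem \ref{spheres}]
The form $\alpha$ may have degenerate orbits which are not short. Replace it by a $C^\infty$-close non-degenerate form which agrees with it near the short orbits, and replace $J$ by a nearby compatible structure. A small perturbation creates no new short orbits, and only short orbits can appear in the buildings we consider. The curves found above are finitely many up to translation, unbroken, and regular by Lemma \ref{regular}. By SFT compactness \cite{BEHWZ} and the implicit function theorem, the classification remains valid for the perturbed data. We can then count by (C).

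Write $q_j=q_{\gamma_j}$, and let $\partial=\sum_lp^{1,l}$ be the contact homology differential, which is $\widehat p$ on $E^1V$. By Cases 2 and 3, $\partial q_0=0$. We claim that $\partial q_j=0$ for $j\geq1$ as well.

Let $\mathcal C$ be the free abelian group on the generators $q_{\gamma_{j,x}}$, graded by $\ind_x(h)$. By Cases 2 and 3, $\partial$ preserves $\mathcal C$, and counts each rigid flow line with some sign. So $\mathcal C\otimes\Z_2$ is the Morse cochain complex of $h$, and $\mathcal C^0=\Z q_j$. Since $H^0(B;\Z_2)\neq0$, the element $\partial q_j$ vanishes mod $2$. If $\partial q_j\neq0$, it is a multiple of a primitive element $y\in\mathcal C^1$, and $\partial y=0$. The reduction of $y$ mod $2$ is then a cocycle which is not a coboundary. This contradicts $H^1(B;\Z_2)=0$, and proves the claim.

By the classification, there are no buildings with $1<|I|\leq k$, and the only one with $|I|=k+1$ is $u_0$. Therefore
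\[
\widehat p\,(q_0\odot q_1\odot\dots\odot q_k)=\pm1,
\]
and $\APT(Y)\leq k$.

The flow-line cylinders of a leg lie over $B\times S^1$, and $H_2(B\times S^1)=0$. So those with the same ends have the same homology class, and $\partial q_j=0$ also with fully twisted coefficients. The curve $u_0$ contributes a monomial in the group ring, which is a unit. Hence the fully twisted torsion of $Y$ is also at most $k$.

Finally, taking $N$ to be the standard sphere and using Proposition \ref{lower}, we get $\APT(\Sp_k)=k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $k=0$, take an overtwisted structure homotopic to $\zeta$ \cite{BEM}. For $k=\infty$, use Theorem \ref{infinite}.

Let $1\leq k<\infty$. The group of homotopy $(2n+1)$-spheres is finite \cite{KM}, so for some $l\geq1$ the $l$-fold connected sum of $\Sp_k$ is diffeomorphic to $S^{2n+1}$. Homotopy classes of almost contact structures on $S^{2n+1}$ form a group under connected sum, with the standard class as identity. Let $\zeta'$ be the inverse of the class of this $l$-fold sum, and consider the almost contact manifold
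\[
N=(\#^{l-1}\Sp_k)\,\#\,(S^{2n+1},\zeta')\,\#\,(M,\zeta).
\]
By Theorem \ref{infinite}, its class contains a contact structure with $\APT=\infty$. With this structure on $N$, the connected sum $\Sp_k\#N$ is $M$, with a contact structure $\xi_k$ homotopic to $\zeta$.

There is a Weinstein cobordism from $\Sp_k\sqcup N$ to $\Sp_k\#N$. By (A),
\[
\APT(M,\xi_k)\geq\min\{\APT(\Sp_k),\APT(N)\}=k .
\]
Theorem \ref{spheres} gives the reverse inequality and, by (D), shows that there is no weak filling. Tightness for $k\geq1$ follows from (B). \qed

\medskip
Corollary \ref{nocob} is immediate from (A) and (B). For Corollary \ref{everywhere}, take the structures $\xi_k$ with $2\leq k<\infty$.

\end{document}
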